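\documentclass{elsarticle}
\usepackage{amssymb,amsmath}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newproof{proof}{Proof}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\op}[1]{\mathopen{[}_{#1}}
\newcommand{\cl}[1]{\mathclose{]}_{#1}}
\newcommand{\md}[1]{{\star}_{#1}}

\begin{document}
\title{No constant-factor approximation for the smallest grammar problem, even with a binary alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smallest grammar problem asks for a context-free grammar of minimum size that generates one given word. For words of length $N$ it can be approximated within a factor $O(\log N)$. Charikar et al.\ proved that ratios below $8569/8568$ are NP-hard to attain when the alphabet is unbounded, and Casel et al.\ extended APX-hardness to an alphabet of 17 letters. These results leave open whether some constant ratio is attainable, and whether the problem is hard at all for binary words. We answer both questions: for every constant $\rho$, it is NP-hard to approximate the size of a smallest grammar of a binary word within the factor $\rho$. The proof first turns a hitting set instance into a word made of labeled brackets, using the superlinear cost of off-line interval sums. It then removes the dependence of the alphabet on the instance, by the block coding that Crespi Reghizzi and San Pietro applied to the Chomsky-Sch\"utzenberger theorem.
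\end{abstract}

\maketitle

\section{Introduction}
In grammar-based compression, a word is represented by a context-free grammar that generates that word and no other. Many practical compressors have this form, and many string problems can be solved on the grammar without expanding it~\cite{Lohrey}. The size $g(w)$ of a smallest grammar for $w$ is the yardstick of all such methods, and its computation is known as the \emph{smallest grammar problem}.

The NP-hardness of the problem goes back to Storer and Szymanski~\cite{SS}. Later, Charikar et al.~\cite{Charikar} proved that no polynomial algorithm attains a ratio below $8569/8568$, unless $\mathrm{P}=\mathrm{NP}$. In the other direction, the same authors and, independently, Rytter~\cite{Rytter} attained the ratio $O(\log(|w|/g(w)))$; see also Je\.z~\cite{Jez}. Charikar et al.\ further observed that a ratio $o(\log|w|/\log\log|w|)$ would improve on the known algorithms for addition chains, but this is not a hardness result. As far as we know, no proof has excluded a large constant ratio.

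The reductions in~\cite{SS,Charikar} use an alphabet that grows with the instance. Casel et al.~\cite{Casel} obtained NP-hardness and APX-hardness for a fixed alphabet of 17 letters, and left smaller alphabets open. Arpe and Reischuk~\cite{AR}, followed by Bannai et al.~\cite{Bannai}, related binary words to arbitrary ones at the price of a constant factor in the ratio, which is 6 in~\cite{Bannai}. Such a loss is too large for transferring the known lower bounds.

Thus the hardness results can be arranged according to the alphabet and to the ratio that they exclude:
\begin{center}
\begin{tabular}{|l||c|c|c|}\hline
Excluded ratio & \emph{unbounded alphabet} & \emph{17 letters} & \emph{2 letters}\\\hline\hline
\emph{some constant} $>1$ & Charikar et al.~\cite{Charikar} & Casel et al.~\cite{Casel} & \\\hline
\emph{every constant} & & & \\\hline
\end{tabular}
\end{center}
We prove the statement in the lower right corner, which implies all the others.

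Our point of departure is the non-erasing Chomsky-Sch\"utzenberger theorem of Crespi Reghizzi and San Pietro~\cite{CRSP}. To make the Dyck alphabet independent of the grammar, they write each bracket label as a numeral of fixed length over a fixed alphabet. To make room for the numerals, they realign the grammar so that its nonterminals derive whole blocks. We use this idea for a lower bound. An arbitrary grammar for a block-coded word can be realigned to the blocks with no increase in size, and the cost of the numerals can be made negligible. Hence the instance-dependent labels of a reduction can be written in binary with no loss.

A similar realignment appears in the proof for unbounded alphabets, where the blocks are nested and each bracket carries a copy of the context of its mate. That proof has three sources. From~\cite{Charikar} we take the idea of representing an edge by a word that becomes cheap once one of its vertices is paid for. The lower bound of Chazelle and Rosenberg~\cite{CR} for interval sums makes the vertices expensive. A standard fact on cylinder intersections~\cite{BNS} controls the many copies of each vertex.

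Sect.~\ref{sec:prel} fixes the notation, states the two results that we import, and derives a family of uniformly expensive intervals. Sect.~\ref{sec:main} studies block codes, proves the main theorem, and gives an example. Sect.~\ref{sec:alph} draws some consequences on the role of the alphabet, and Sect.~\ref{sec:concl} says what remains open.

\section{Preliminaries and basic properties}\label{sec:prel}
We write $[n]=\{1,\dots,n\}$, and logarithms are in base 2. An \emph{occurrence} is a factor of a word together with its position. A \emph{cut} is the place between two consecutive positions.

A \emph{grammar} is here a context-free grammar with one rule per nonterminal, no empty right side and no recursion, so that each nonterminal derives exactly one word. Its \emph{size} is the total length of the right sides, and $g(w)$ is the least size of a grammar for $w\neq\varepsilon$. Clearly, $g(w)$ is at least the number of distinct letters of $w$, and erasing some letters everywhere in $w$ does not increase it.

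A grammar is \emph{reduced} if all nonterminals are reachable and each of them, except the axiom, occurs at least twice in the right sides and has a right side of length at least two. Any grammar can be reduced, by deleting and substituting rules, without increasing its size.

A \emph{word chain} (cf.~\cite{BB}), or simply a \emph{chain}, is a finite set $\C$ of words of length at least two, each of which is the product of two words that are letters or members of $\C$. The chain \emph{computes} its members and all letters. Let $c(w)$ be the least cardinality of a chain computing $w$. By splitting long rules in one direction, and reading products as rules in the other, we have
\begin{equation}\label{eq:cg}
c(w)\le g(w)\le 2c(w)\qquad\text{for }|w|\ge2 .
\end{equation}

\subsection{Past results used in the proofs}
A hypergraph $H=(V,E)$ is \emph{$k$-bounded} if every edge has between 1 and $k$ vertices and every vertex lies in between 1 and $k$ edges. Let $\tau(H)$ be the least size of a \emph{hitting set}, i.e., of a set of vertices that meets every edge. For a $k$-bounded hypergraph,
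\begin{equation}\label{eq:bounded}
|E|\le k\,\tau(H),\qquad |V|\le k^2\tau(H).
\end{equation}

\begin{theorem}[\cite{Trevisan,CC}]\label{th:hs}
For every constant $\rho$ there is $k\ge2$ such that, given a $k$-bounded hypergraph $H$ and an integer $s$, it is NP-hard to distinguish $\tau(H)\le s$ from $\tau(H)>\rho s$.
\end{theorem}
This follows from the gap $\ln B-O(\ln\ln B)$ for dominating sets in graphs of degree at most $B$, which Chleb\'ik and Chleb\'ikov\'a~\cite{CC} derive from Trevisan's result on set cover~\cite{Trevisan}. Indeed, the closed neighborhoods of such a graph form a $(B+1)$-bounded hypergraph.

Let $z_1,z_2,\dots$ be distinct letters. We identify an \emph{interval} $[a,b]$ with the word $z_az_{a+1}\cdots z_b$. For a family $Q$ of intervals, $f(Q)$ is the least cardinality of a chain computing all of them. Let $F(m)$ be the maximum of $f(Q)$ over the families of $m$ intervals included in $[1,2m]$.

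\begin{theorem}[Chazelle and Rosenberg~\cite{CR}]\label{th:cr}
The ratio $F(m)/m$ is unbounded.
\end{theorem}
More precisely, \cite{CR} proves that computing the sums of $m$ given intervals of an array of length $n$ takes $\Omega(n+m\,\alpha(m,n))$ semigroup additions in the worst case, where $\alpha$ is the inverse Ackermann function. A chain is a particular computation in that model, and we take $n=m$.

\subsection{Uniformly expensive intervals}
We need a family in which every large subfamily is expensive too. An extremal choice provides it.

\begin{lemma}\label{lm:int}
For every $W_0$ there exist $W\ge W_0$, an integer $m$, and a family $Q$ of $m$ intervals included in $[1,2m]$, such that $f(Q)=Wm$ and
\[
f(Q')\ge W|Q'|-2m\qquad\text{for every subfamily }Q'\text{ of }Q.
\]
\end{lemma}
\begin{proof}
Take the least $m$ with $F(m)\ge W_0m$, a family $Q$ with $f(Q)=F(m)$, and $W=F(m)/m$. Then $F(j)\le Wj$ for all $j\le m$.

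The endpoints of any $j$ intervals of $Q$ delimit fewer than $2j$ consecutive pieces of $z_1\cdots z_{2m}$. We can compute all the pieces with at most $2m$ products, and then treat them as letters. Hence these $j$ intervals cost at most $2m+Wj$. Since a union of chains is a chain,
\[
Wm=f(Q)\le f(Q')+2m+W(m-|Q'|).\qquad\qed
\]
\end{proof}

\section{New inapproximability result}\label{sec:main}
We first develop the block coding, which is independent of the rest. The main theorem and its proof come next.

\subsection{Preliminaries on block codes}\label{sec:codes}
The first lemma realigns a grammar to the blocks of a code, as the quotiented normal form of~\cite{CRSP} does. For a single word and a redundant code, realignment turns out to be free.

\begin{lemma}\label{lm:code}
Let $\Gamma$ be an alphabet and $\ell=4\lceil\log(2|\Gamma|)\rceil+6$. There is a homomorphism $\varphi:\Gamma^*\to\{0,1\}^*$, mapping each letter to a word of length $\ell$, such that for every $u\in\Gamma^+$
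\[
g(u)\le g(\varphi(u))\le g(u)+\ell\,|\Gamma| .
\]
\end{lemma}
\begin{proof}
Number the pairs $(a,i)\in\Gamma\times\{0,1\}$ with $t=\lceil\log(2|\Gamma|)\rceil$ bits. The \emph{numeral} of the pair with bits $o_1\cdots o_t$ is $\beta(a,i)=110\,o_10\,o_20\cdots o_t0$. Let $\varphi(a)=\beta(a,0)\beta(a,1)$. The second inequality follows by adding one rule for each letter of $\Gamma$.

In $\varphi(u)$ the factor $11$ occurs only at the beginning of a numeral. Hence numerals occur only at their intended positions. In each block $\varphi(a)$, call the first position of $\beta(a,1)$ an \emph{anchor} with label $a$. A factor is \emph{long} if its length is at least $\ell$, and \emph{short} otherwise. An occurrence of a long factor contains at least one anchor, and an occurrence of a short factor at most one.

If an occurrence of a long factor contains an anchor, it also contains the first or the last position of that block. It then contains one of the two numerals of the block, which reveals the position and the label of the anchor. Therefore the relative positions and the labels of the anchors are the same in all occurrences of a long factor.

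Take a reduced grammar for $\varphi(u)$ and keep only the nonterminals that derive long words; the axiom is one of them. In the rule of such a nonterminal $A$, replace each symbol deriving a short word by the label of the anchor that it covers inside the word of $A$, and delete it if it covers none. This is well defined by the previous paragraph. By induction, $A$ now derives the sequence of labels of its anchors. Thus the axiom derives $u$, and the size has not increased.\qed
\end{proof}

The additive term $\ell|\Gamma|$ may exceed $g(u)$. To make it negligible, we take quadratically many copies of a word over an alphabet that grows only linearly. Call a word \emph{plain} if no two consecutive letters are equal.

\begin{lemma}\label{lm:copies}
Let $w$ be a plain word over $[\sigma]$ and let $p>\sigma+1$ be a prime. One can construct a word $u$ of length $p^2(|w|+2)$, over $(\sigma+2)p$ letters, such that $g(u)=p^2(g(w)+2)$.
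\end{lemma}
\begin{proof}
Let $w'$ be $w$ preceded by the new letter $0$ and followed by the new letter $\sigma+1$, so that $g(w')=g(w)+2$. For $0\le i,j<p$, let $\lambda_{ij}$ be the affine map of the field $\mathbb{F}_p$ with $\lambda_{ij}(0)=i$ and $\lambda_{ij}(\sigma+1)=j$. The \emph{copy} $(i,j)$ is obtained from $w'$ by renaming each letter $a$ as $(a,\lambda_{ij}(a))$. Let $u$ be the product of all copies in lexicographic order. Joining the axiom rules of their smallest grammars gives $g(u)\le p^2g(w')$.

A factor of length two inside a copy gives the values of $\lambda_{ij}$ at two distinct points, so it determines the copy. The factor of length two that straddles the end of copy $(i,j)$ is $(\sigma+1,j)(0,i')$, where $i'=i$ if $j<p-1$ and $i'=i+1$ otherwise. It occurs only once in $u$.

Consequently, if a factor of length at least two is repeated in $u$, all its occurrences lie in one and the same copy. In a reduced grammar for $u$, each nonterminal other than the axiom thus belongs to a single copy. Cutting the axiom rule at the ends of the copies splits the grammar into $p^2$ disjoint grammars, one for each copy. Hence $g(u)\ge p^2g(w')$.\qed
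\end{proof}

\begin{proposition}\label{pr:binary}
Given a plain word $w$ over any alphabet, one can compute in polynomial time a prime $p$ and a binary word $w^*$, of length $O(p^2|w|\log p)$, such that
\[
p^2\,(g(w)+2)\;\le\; g(w^*)\;<\;p^2\,(g(w)+3).
\]
\end{proposition}
\begin{proof}
Let $w$ have $\sigma$ distinct letters. Apply Lm.~\ref{lm:copies} and then Lm.~\ref{lm:code}, with $|\Gamma|=(\sigma+2)p$ and $\ell\in O(\log p)$. Choose the least prime $p$ with $p>(\sigma+2)\ell$, which is polynomial in $\sigma$. Then $\ell|\Gamma|<p^2$.\qed
\end{proof}

\subsection{Main result and proof}
\begin{theorem}\label{th:main}
For every constant $\rho\ge1$, given a word $w\in\{0,1\}^+$ and an integer $t$, it is NP-hard to distinguish $g(w)\le t$ from $g(w)>\rho t$. Hence, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm approximates the smallest grammar problem within a constant factor, even for binary words.
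\end{theorem}
The proof has two parts. The longer one, Th.~\ref{th:unb}, allows an unbounded alphabet. The passage to two letters is in Sect.~\ref{sec:binary}.

\subsubsection{The case of an unbounded alphabet}
In the reduction of~\cite{Charikar}, choosing a vertex costs one short rule. This is no more than the cost that every grammar pays in any case, and the gap is therefore small. We make the choice of a vertex far more expensive than everything else.

Consider a word with distinct letters, to be called a line. All its prefixes and suffixes can be computed at linear cost, whereas the intervals of Lm.~\ref{lm:int} cost about $W$ each. We assign lines to the vertices. For an edge, we arrange that a suffix of the line of each vertex is a prefix of the line of the next one, and we form a word by overlapping the lines. This word starts inside the first line and ends inside the last. One can advance from its left end by suffixes of lines, and from its right end by prefixes. The two ways meet only through an expensive interval, which may be taken in any one of the lines.

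To obtain the overlaps, we insert pieces of each line into its neighbors. This is a recursive definition, and we use many copies of each vertex to make it well founded.

\begin{theorem}\label{th:unb}
For every $k\ge2$ there exist an integer $M>0$ and a polynomial-time algorithm that maps each $k$-bounded hypergraph $H=(V,E)$ to a word $w_H$, of length $O(|E|)$, such that
\[
\tfrac14\,M\,\tau(H)\;\le\; c(w_H)\;\le\;3M\,\tau(H).
\]
\end{theorem}
The constant $M$ and the constant in the length bound depend only on $k$. The rest of this subsection proves the theorem; we write $\tau$ for $\tau(H)$.

\paragraph{Parameters}
Let $\kappa=k^2$ and $d=4k\kappa^2$. A \emph{cylinder intersection} is a set $Z_1\cap\dots\cap Z_\kappa\subseteq[d]^\kappa$ such that, for each $i$, membership in $Z_i$ does not depend on the $i$-th coordinate~\cite{BNS}.

\begin{claim}\label{cl:chi}
There is a coloring $\chi:[d]^\kappa\to[\kappa]$ such that every cylinder intersection with at least $d^\kappa/(2k)$ points contains all $\kappa$ colors.
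\end{claim}
\begin{proof}
There are at most $2^{\kappa d^{\kappa-1}}$ cylinder intersections. Under a uniformly random coloring, a set of at least $d^\kappa/(2k)$ points misses a given color with probability at most $\exp(-d^\kappa/(2k\kappa))=\exp(-2\kappa d^{\kappa-1})$. The claim follows from $\kappa\,2^{\kappa d^{\kappa-1}}\exp(-2\kappa d^{\kappa-1})<1$. $\blacksquare$
\end{proof}

Apply Lm.~\ref{lm:int} with $W_0=20k^2d$, obtaining $W$, $m$ and the intervals $I_q=[a_q,b_q]$, $q\in[m]$. We number them so that $a_1\le\dots\le a_m$. Put
\[
\Lambda=m\,(md)^{\kappa-1},\qquad M=W\Lambda .
\]
All these objects depend only on $k$, and $M$ is an integer because $Wm$ is.

Since $H$ is $k$-bounded, greedy coloring gives two maps. The \emph{level} $\lev:V\to[\kappa]$ is injective on each edge, and the \emph{color} $\col:E\to[\kappa]$ is different on any two edges that share a vertex.

\paragraph{Lines and tasks}
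A \emph{point} is a tuple $x=(x_1,\dots,x_\kappa)$ with $x_i=(q_i,y_i)\in[m]\times[d]$. We write $y(x)=(y_1,\dots,y_\kappa)$ and order $[m]\times[d]$ lexicographically.

For a vertex $v$ and a point $x$, the \emph{line} $L(v,x)$ is the pair formed by $v$ and by the tuple obtained from $x$ by deleting coordinate $\lev(v)$. Its level is $\lev(v)$. Each vertex has $\Lambda/m$ lines.

A \emph{task} is a pair $T=(e,x)$ with $e\in E$ and $\chi(y(x))=\col(e)$. There are at most $d\Lambda|E|$ tasks. The task $T$ \emph{visits} the lines $L(v,x)$, $v\in e$, in order of increasing level. Its \emph{address} on a visited line of level $i$ is $x_i$. The line and the address determine $x$, hence $\col(e)$, hence $e$. Therefore the tasks that visit a given line have distinct addresses.

If $T$ visits line $L$ immediately after line $K$, we call $J=(T,K,L)$ a \emph{junction}, and we say that it \emph{leaves} $K$ and \emph{enters} $L$.

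Each line $L$ is laid out as a sequence of \emph{items}, which are markers and ports. The \emph{markers} are letters $z^L_1,\dots,z^L_{2m}$, private to $L$, in this order. \emph{Gap} $j$ is the place between $z^L_j$ and $z^L_{j+1}$; gaps $0$ and $2m$ are at the two ends. A task that visits $L$ with address $(q,y)$ has an \emph{entry port} in gap $a_q-1$ and an \emph{exit port} in gap $b_q$. Thus the markers between its two ports are those of $I_q$.

Within each gap we put the exit ports first, in any order, and then the entry ports by increasing address. Since the numbers $a_q$ are nondecreasing,
\begin{equation}\label{eq:order}
\text{the entry ports of a line appear by increasing address.}
\end{equation}
A line has at most $2md$ ports, hence at most $4md$ items.

\paragraph{The word $w_H$}
We now assign a word to each port; the word of a sequence of items is the product of their words. For each junction $J=(T,K,L)$ we introduce three new letters $\op J$, $\md J$, $\cl J$ and two words:
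\begin{itemize}
\item $P_J$ is the word of the items of $L$ that precede the entry port of $T$;
\item $S_J$ is the word of the items of $K$ that follow the exit port of $T$.
\end{itemize}
The two ports of $J$ receive the following words:
\begin{equation}\label{eq:ports}
\text{exit port of $T$ in $K$: }\;\op J\,P_J\,\md J\,,\qquad
\text{entry port of $T$ in $L$: }\;\md J\,S_J\,\cl J\,.
\end{equation}
The entry port of a task in its first line, and its exit port in its last line, receive the empty word.

\begin{claim}\label{cl:wf}
The recursion defining $P_J$ and $S_J$ is well founded, and the lengths of these words are bounded by a constant depending only on $k$.
\end{claim}
\begin{proof}
Consider the tree whose nodes are the sequences $(x_\kappa,x_{\kappa-1},\dots,x_i)$ and the empty sequence, with prefixes as ancestors. Traverse it depth first, taking the children of each node by increasing last component. This gives each node an opening time and a closing time.

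Let $J=(T,K,L)$, with $T=(e,x)$ and $L$ of level $i$. Put $\nu(J)=(x_\kappa,\dots,x_i)$. The \emph{rank} of $P_J$ is the opening time of $\nu(J)$, and the rank of $S_J$ is its closing time. We check that each word is defined from words of smaller rank, using the fact that the points of two tasks visiting the same line differ only at the level of that line.
\begin{enumerate}
\item $P_J$ uses $S_{J'}$, where $J'$ enters $L$ at an earlier port. By~\eqref{eq:order}, $\nu(J')$ is an earlier sibling of $\nu(J)$, so it closes before $\nu(J)$ opens.
\item $P_J$ uses $P_{J'}$, where $J'$ leaves $L$. Then $J'$ enters a line of level greater than $i$, so $\nu(J')$ is a proper ancestor of $\nu(J)$ and opens earlier.
\item $S_J$ uses $S_{J'}$, where $J'$ enters $K$. The level of $K$ is less than $i$, so $\nu(J')$ is a proper descendant of $\nu(J)$ and closes earlier.
\item $S_J$ uses $P_{J'}$, where $J'$ leaves $K$. Then $\nu(J')$ and $\nu(J)$ are both prefixes of $(x_\kappa,\dots,x_1)$, so the former opens before the latter closes.
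\end{enumerate}
The number of ranks and the number of items of a line depend only on $k$, and the length bound follows. $\blacksquare$
\end{proof}

Let $\widehat L$ be the word of all the items of $L$, called a \emph{line word}. For $J=(T,K,L)$, define the \emph{overlap} $O_J$ and the \emph{bridge} $B_J$ by
\[
O_J=P_J\,\md J\,S_J,\qquad B_J=\op J\,O_J\,\cl J .
\]
By~\eqref{eq:ports}, $\op JO_J$ is a suffix of $\widehat K$, and $O_J\cl J$ is a prefix of $\widehat L$.

Let task $T$ visit the lines $L_1,\dots,L_r$, with junctions $J_1,\dots,J_{r-1}$. Let $Y_i$ be the word of the items of $L_i$ that lie strictly between the two ports of $T$. Define
\[
D_T=Y_1\,B_{J_1}\,Y_2\,B_{J_2}\cdots B_{J_{r-1}}\,Y_r,\qquad\qquad w_H=\prod_T D_T\,\#_T ,
\]
where the tasks are taken in any order and each \emph{separator} $\#_T$ is a new letter. By Claim~\ref{cl:wf}, $w_H$ has length $O(|E|)$ and is computable in polynomial time.

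The \emph{window} of $L_i$ in $D_T$ is the occurrence
\[
O_{J_{i-1}}\,\cl{J_{i-1}}\;Y_i\;\op{J_i}\,O_{J_i},
\]
where the part before $Y_i$ is omitted if $i=1$, and the part after it if $i=r$. By construction, the window is a copy of $\widehat{L_i}$, or of the part of it that begins at the entry port (if $i=1$) and ends at the exit port (if $i=r$). Every occurrence in $D_T$ either contains one of the displayed bridges or lies in a window.

\paragraph{The upper bound}
\begin{claim}\label{cl:upper}
$c(w_H)\le 3M\tau$.
\end{claim}
\begin{proof}
For every line, put in the chain:
\begin{itemize}
\item the words of its ports, with one intermediate product for each;
\item the words of all initial and final segments of its sequence of items;
\item the words of all initial and final segments of each of its gaps.
\end{itemize}
Every $P_J$ and $S_J$ is among these words, so each of them that has length at least two is a product of two shorter ones or of letters. They number at most $4md+8md+4md=16md$ per line, hence at most $16d\Lambda|V|$ altogether.

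Fix a hitting set of size $\tau$, and consider each line $L$ of each of its vertices. For every interval $[a,b]$ in an optimal chain for $I_1,\dots,I_m$, add the word of the items from $z^L_a$ to $z^L_b$. Each step of that chain now takes two products, since the word of a gap must be inserted. The total cost is at most $2Wm\cdot\tau\Lambda/m=2M\tau$.

Every task $T$ visits some line $L_i$ of a vertex of the hitting set. The word $Y_i$ is then a product of three available words: a final segment of a gap, the word just added for the interval of $T$, and an initial segment of a gap. Moreover,
\begin{equation}\label{eq:factor}
D_T=\Big(\prod_{j<i}\big(Y_j\,\op{J_j}O_{J_j}\big)\cdot\cl{J_j}\Big)\cdot Y_i\cdot\Big(\prod_{j>i}\op{J_{j-1}}\cdot\big(O_{J_{j-1}}\cl{J_{j-1}}\,Y_j\big)\Big).
\end{equation}
The inner parenthesized factors are words of final and of initial segments of $L_j$, respectively. Hence $2k$ products suffice for $D_T$, and two more insert it in $w_H$. By~\eqref{eq:bounded},
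\[
c(w_H)\le 2M\tau+16d\Lambda|V|+(2k+2)d\Lambda|E|\le 2M\tau+20k^2d\Lambda\tau\le3M\tau .\quad\blacksquare
\]
\end{proof}

\paragraph{Occurrences in line words}
For the lower bound we need to know where a given factor can occur. The definition of $\widehat L$ gives it a \emph{parse tree}. The children of the root are the items of $L$. A nonempty port has three children, as in~\eqref{eq:ports}; the middle one is a \emph{filler} node $P_J$ or $S_J$. The children of a filler are the items of an initial or final segment of some line, and so on. The markers and ports that are children of the root are called \emph{top-level}.

\begin{claim}\label{cl:bridge}
No bridge is a factor of a line word, and every bridge occurs exactly once in $w_H$.
\end{claim}
\begin{proof}
Suppose that $B_J=\op JP_J\md JS_J\cl J$ occurs in a line word. The parent of its first letter is an exit port with word $\op JP_J\md J$. The parent of its last letter is an entry port with word $\md JS_J\cl J$. By comparing lengths, the displayed letter $\md J$ is a child of both ports, which is impossible in a tree.

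An occurrence of $B_J$ in $w_H$ lies in some $D_T$ and, by the first part, in no window. It therefore contains one of the displayed bridges $B_{J'}$ of $D_T$. Every proper factor of $B_J$ is a factor of $\op JO_J$ or of $O_J\cl J$, hence of a line word, so it cannot be $B_{J'}$. Thus the occurrence is the displayed one, and $J=J'$. $\blacksquare$
\end{proof}

For $1\le j<2m$, let $G^L_j$ be the word of the items of $L$ from $z^L_j$ to $z^L_{j+1}$, both included.

\begin{claim}\label{cl:rigid}
Consider an occurrence of $G^K_j$ in a line word, and the parent of its first letter in the parse tree. The children of this node include all the items of $K$ from $z^K_j$ to $z^K_{j+1}$, and these items spell the given occurrence.
\end{claim}
\begin{proof}
The children of the parent form an initial or final segment of $K$, possibly the whole line. If the segment includes $z^K_{j+1}$, we are done. Otherwise the parent is a filler $P_J$, where $J$ enters $K$ at a port in gap $j$. This filler is preceded by $\op J$. After its end, the occurrence of $G^K_j$ continues with the word $\md JS_J\cl J$ of that port. Then $B_J$ occurs in a line word, against Claim~\ref{cl:bridge}. $\blacksquare$
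\end{proof}

\paragraph{Realigning a chain to the markers}
Let $\C$ be any chain computing $w_H$, and fix one factorization for each of its members. Let $\C^{\mathrm{line}}$ be the set of its members that are factors of line words.

The \emph{trace} of an occurrence in $\widehat L$ is the sequence of top-level markers that it contains; it is an interval, possibly empty. Let $\C_L$ be the set of the traces of length at least two of all occurrences of members of $\C$ in $\widehat L$. The next claim says that, apart from prefixes and suffixes, a single product never helps two lines.

\begin{claim}\label{cl:trace}
Each $\C_L$ is a chain, and $\sum_L|\C_L|\le|\C^{\mathrm{line}}|+4\Lambda|V|$.
\end{claim}
\begin{proof}
For $I\in\C_L$, choose a shortest word $A\in\C$ having an occurrence in $\widehat L$ with trace $I$, and choose one such occurrence. We call $A$ the \emph{witness} of $(L,I)$. The fixed factorization of $A$ defines a cut of the occurrence. By minimality, there are top-level markers on both sides of the cut. The traces of the two sides are single markers or members of $\C_L$, and their product is $I$. Hence $\C_L$ is a chain.

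Call $I$ \emph{inner} if it contains neither $z^L_1$ nor $z^L_{2m}$. Each line has at most $4m$ intervals that are not inner, and there are $\Lambda|V|/m$ lines. It remains to show that distinct pairs $(L,I)$ and $(K,I')$, with $I$ and $I'$ inner, have distinct witnesses.

Suppose that both have the witness $A$. In the chosen occurrence of $A$ in $\widehat K$, the cut lies between two consecutive top-level markers $z^K_j$ and $z^K_{j+1}$ that belong to the occurrence. Thus $A$ contains a specific occurrence of $G^K_j$, with the cut inside it. Transfer it to the chosen occurrence of $A$ in $\widehat L$, and let $N$ be the parent of its first letter in the parse tree of $\widehat L$.

If $N$ is the root, then $K=L$ and this first letter is the top-level $z^L_j$. The two occurrences of $A$ then coincide, so $I=I'$.

Otherwise $N$ is a filler, and it lies within a top-level port of $L$. By Claim~\ref{cl:rigid}, the cut is inside $N$, hence inside that port. The occurrence of $A$ in $\widehat L$ contains top-level markers on both sides of the cut, so it contains the whole port, and in particular $N$. Now the word of $N$ is a prefix or a suffix of $\widehat K$. By Claim~\ref{cl:rigid} again, our occurrence of $G^K_j$ has in it the same position as the top-level one. Transferring back, the chosen occurrence of $A$ in $\widehat K$ contains this prefix or suffix of $\widehat K$. Hence $I'$ contains $z^K_1$ or $z^K_{2m}$, and is not inner. $\blacksquare$
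\end{proof}

\begin{claim}\label{cl:select}
There are sets $Q_L\subseteq[m]$, one for each line, such that:
\begin{enumerate}
\item every task visits some line $L$ with an address $(q,y)$ such that $q\in Q_L$;
\item $W\sum_L|Q_L|\le|\C|+6\Lambda|V|$.
\end{enumerate}
\end{claim}
\begin{proof}
The fixed factorizations define a binary derivation tree of $w_H$. Call an internal node \emph{high} if the occurrence that it spans contains a separator or a bridge, and let $h$ be the number of high nodes. By Claim~\ref{cl:bridge}, the word of a high node occurs only once in $w_H$ and is not a factor of a line word. Hence distinct high nodes carry distinct words, and
\begin{equation}\label{eq:high}
h+|\C^{\mathrm{line}}|\le|\C| .
\end{equation}
The root is high, and so is the parent of every other high node. The children of high nodes that are not themselves high therefore divide $w_H$ into $h+1$ \emph{pieces}. Each separator is a piece by itself, and no piece contains a bridge. If $D_T$ consists of $n_T$ pieces, then $\sum_Tn_T\le h$.

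Fix a task $T$, with the notation $L_i$, $J_i$, $r$ used above. Inside each bridge $B_{J_i}$ there is a cut between two pieces; select one and call it cut $i$. It is \emph{early} if it precedes the letter $\md{J_i}$, and \emph{late} otherwise. Regard the beginning of $D_T$ as a late cut $0$, and its end as an early cut $r$. Then, for some $i$, cut $i-1$ is late and cut $i$ is early.

The factor between these two cuts lies in the window of $L_i$. Viewed in $\widehat{L_i}$, it begins in the entry port of $T$ and ends in the exit port of $T$, or at these ports if they are empty. Its trace is therefore exactly $I_q$, where $(q,y)$ is the address of $T$ on $L_i$. The factor consists of at most $n_T$ pieces, and the trace of each piece is empty, a single marker, or a member of $\C_{L_i}$. So we can compute $I_q$ by adding at most $n_T$ words to $\C_{L_i}$. We put $q$ in $Q_{L_i}$.

Doing this for every task gives part (1). By Claim~\ref{cl:trace} and~\eqref{eq:high},
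\[
\sum_L f\big(\{I_q\mid q\in Q_L\}\big)\le\sum_L|\C_L|+h\le|\C|+4\Lambda|V| .
\]
By Lm.~\ref{lm:int}, the left side is at least $W\sum_L|Q_L|-2\Lambda|V|$, which gives part (2). $\blacksquare$
\end{proof}

\paragraph{Recovering a hitting set}
Different lines of the same vertex may have different sets $Q_L$. The coloring $\chi$ prevents a chain from gaining much in this way.

\begin{claim}\label{cl:decode}
$\sum_L|Q_L|\ge\Lambda\tau/2$.
\end{claim}
\begin{proof}
For a point $x$, let
\[
U(x)=\{v\in V\mid q_{\lev(v)}\in Q_{L(v,x)}\}.
\]
Choose $x$ uniformly at random. For each $v$, the pair $(L(v,x),q_{\lev(v)})$ is uniform over $\Lambda$ values. Hence the expected size of $U(x)$ is $\sum_L|Q_L|/\Lambda$.

Fix an edge $e$ and the values $q_1,\dots,q_\kappa$. The condition $v\notin U(x)$ does not depend on $y_{\lev(v)}$, and the vertices of $e$ have distinct levels. So the tuples $y(x)$ for which $U(x)$ misses $e$ form a cylinder intersection. This set contains no tuple of color $\col(e)$: for such a tuple, $(e,x)$ is a task, and $U(x)$ meets $e$ by part (1) of Claim~\ref{cl:select}. By Claim~\ref{cl:chi}, $U(x)$ misses $e$ with probability less than $1/(2k)$.

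Adding to $U(x)$ one vertex of each edge that it misses gives a hitting set. Taking expectations and using~\eqref{eq:bounded},
\[
\tau\le\frac1\Lambda\sum_L|Q_L|+\frac{|E|}{2k}\le\frac1\Lambda\sum_L|Q_L|+\frac\tau2 .\quad\blacksquare
\]
\end{proof}

By Claims~\ref{cl:select} and~\ref{cl:decode}, by~\eqref{eq:bounded}, and since $W\ge24k^2$,
\[
|\C|\ge \tfrac12W\Lambda\tau-6k^2\Lambda\tau\ge\tfrac14M\tau .
\]
Together with Claim~\ref{cl:upper}, this proves Th.~\ref{th:unb}.\qed

\subsubsection{An example}
We illustrate the ports and the factorization~\eqref{eq:factor} on toy lines with three markers each. The lines $K$, $K'$, $L$ have markers $a_i$, $c_i$, $b_i$, respectively. Task $T'$ visits $K'$ and then $L$, with intervals $c_1c_2$ and $b_2$; its junction is numbered 1. Task $T$ visits $K$ and then $L$, with intervals $a_2$ and $b_3$; its junction is numbered 2. In order of definition,
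\[
P_1=b_1,\qquad S_1=c_3,\qquad P_2=b_1\,\md1\,c_3\,\cl1\,b_2,\qquad S_2=a_3 .
\]
The line words of $K$ and $L$ share the overlap $O_2$:
\[
\widehat K=a_1a_2\,\op2\,\underbrace{b_1\,\md1\,c_3\,\cl1\,b_2\,\md2\,a_3}_{O_2},\qquad
\widehat L=\underbrace{b_1\,\md1\,c_3\,\cl1\,b_2\,\md2\,a_3}_{O_2}\,\cl2\,b_3 .
\]
The word of task $T$ has the two factorizations
\[
D_T=\big(a_2\,\op2\,O_2\big)\cdot\cl2\cdot b_3=a_2\cdot\op2\cdot\big(O_2\,\cl2\,b_3\big).
\]
The first cuts the bridge late. It uses a suffix of $\widehat K$ and needs the interval $b_3$ of $L$. The second cuts it early. It uses a prefix of $\widehat L$ and needs the interval $a_2$ of $K$. In the actual construction, these intervals are the expensive ones.

\subsection{Words over a binary alphabet}\label{sec:binary}
We now prove Th.~\ref{th:main}. Take the constant $k$ given by Th.~\ref{th:hs} for the factor $84\rho$, and an instance $(H,s)$. By Th.~\ref{th:unb} and~\eqref{eq:cg},
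\[
\tfrac14M\tau(H)\le g(w_H)\le6M\tau(H).
\]
Choose a new letter and insert it after every letter of $w_H$, obtaining a plain word $w$. Erasing it shows that $g(w)\ge g(w_H)$. Adding one rule of length two for each letter of $w_H$ shows that $g(w)\le3g(w_H)$.

Let $p$ and $w^*$ be given by Prop.~\ref{pr:binary}. Then
\[
\tfrac14\,p^2M\tau(H)\le g(w^*)<p^2\big(18M\tau(H)+3\big)\le21\,p^2M\tau(H).
\]
Put $t=21p^2Ms$. If $\tau(H)\le s$, then $g(w^*)\le t$. If $\tau(H)>84\rho s$, then $g(w^*)>\rho t$.\qed

\section{Size of the alphabet and relation with known reductions}\label{sec:alph}
Once Th.~\ref{th:unb} is available, any alphabet reduction that loses a constant factor, such as those of~\cite{AR,Bannai}, also excludes constant-ratio algorithms for binary words. The reduction of Sect.~\ref{sec:codes} says more, because it is exact: for every plain word $w$,
\[
g(w)=\big\lfloor g(w^*)/p^2\big\rfloor-2 .
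\]
The words used in the reduction of~\cite{Charikar} are plain. Hence Prop.~\ref{pr:binary} alone, with no appeal to Th.~\ref{th:unb}, gives a short proof of the hardness part of the next statement. Membership in NP is immediate.

\begin{corollary}
Deciding whether $g(w)\le t$ is NP-complete over every fixed alphabet with at least two letters.
\end{corollary}
The bound two is optimal unless $\mathrm{P}=\mathrm{NP}$, since over one letter the instances form a sparse set~\cite{Mahaney}.

Every binary word of length $N$ has a grammar of size $O(N/\log N)$~\cite{BB}. Because our codewords have logarithmic length, the hard instances are within a constant factor of this maximum.

\begin{corollary}
For every $\rho$ there is $\delta>0$ such that Th.~\ref{th:main} holds for the binary words $w$ that satisfy $g(w)\ge\delta|w|/\log|w|$.
\end{corollary}
\begin{proof}
We use the notation of Sect.~\ref{sec:binary}; all hidden constants depend on $k$. By Th.~\ref{th:unb} and~\eqref{eq:bounded}, $|w|\in O(\tau(H))$ and $g(w)\in\Omega(\tau(H))$. By Prop.~\ref{pr:binary}, $|w^*|\in O(p^2|w|\log p)$ and $g(w^*)\ge p^2g(w)$. Since $p\le|w^*|$, the bound follows.\qed
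\end{proof}

\section{Conclusion}\label{sec:concl}
Unless $\mathrm{P}=\mathrm{NP}$, the smallest grammar problem has no constant-factor approximation, and two letters suffice for this to hold. By~\eqref{eq:cg}, the same is true for shortest word chains, and for any measure of grammar size that is within a constant factor of the one used here.

The proof separates two matters. The hardness is created with labeled brackets over an alphabet that depends on the instance. That dependence is then removed by block coding, as in the grammar-independent Chomsky-Sch\"utzenberger theorem.

We have not determined the growth of the best attainable ratio. The sizes of our gadgets come from an inverse Ackermann lower bound, so they grow extremely fast with the ratio to be excluded, and a wide gap remains with the logarithmic upper bound. Replacing interval sums by a family of factors with a larger provable cost may narrow it.

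\end{document}
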